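\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}
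\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\allowdisplaybreaks

\title[Diffusion-limited kinetics in a crowded medium]{Kinetic limits of particle-based
stochastic reaction-drift-diffusion models in a crowded medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Brownian molecules that bind, dissociate and change type while moving through a
three-dimensional bath of interacting Brownian crowders. The crowders have a hard core and a
fixed positive density, and no potential or binding kernel is weakened as the system grows.
In the diffusion-limited scaling we prove that the concentration fields of the reactants
converge, for all times, to the solution of a reaction-diffusion system with mass action
kinetics. The diffusivities and rate constants of this system are given by cell problems for
one and for two molecules in the infinite bath. Detailed balance of the network is not
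required. The bath may have any activity at which its translation invariant Gibbs measure is
unique, and no spectral gap or mixing rate is assumed. The limit shows how crowding slows
transport, shifts binding equilibria and alters the probability of rebinding.
\end{abstract}

\maketitle

\section{Introduction}

We consider a particle-based stochastic reaction-drift-diffusion (PBSRDD) model of chemistry in
a crowded medium. Dilute reactants diffuse among a dense population of inert, mobile crowders,
and interact with them through short-range potentials of order one. Our goal is to derive the
macroscopic equations for the reactant concentrations and to identify their coefficients.

In the volume reactivity model of Doi \cite{Doi}, two molecules react at a rate that depends on
their separation. Fr\"ohner and No\'e \cite{FN} combined this mechanism with pair potentials,
accepting each proposed reaction with a Metropolis probability. Heldman, Isaacson, Liu and
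Spiliopoulos \cite{HILS} proved that the resulting PBSRDD model has a mean field limit, given
by nonlocal equations with concentration-dependent reaction coefficients. Related limits are
obtained in \cite{IMS,LLN,ILS}. In \cite{HILS} the pair potentials and the bimolecular kernels
are divided by the system size and have macroscopic range, so that no single neighbor has a
noticeable effect on a molecule.

A main reason for including potentials, however, is volume exclusion, and this is a strong
effect of a few neighbors. Crowding slows diffusion, changes equilibrium constants, and keeps
molecules together after they meet or dissociate. These effects compete. They have been studied
extensively through simulation and approximate theories \cite{ZRM,KY,Dor,BS,FN,Acda}. It is
natural to ask whether mass action kinetics survives in a crowded medium, and if so with which
constants. We answer both questions for the following model.

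The particles move on a torus of side $N$, measured in crowder diameters. There are of order
$N^3$ crowders and of order $N$ reactants. Between reactions, and on the diffusive time scale,
each particle $q$ obeys
\begin{equation}\label{sde}
dX_q=-N^2D_q\nabla_qH\,dt+N\sqrt{2D_q}\,dB_q ,
\end{equation}
where $H$ is a sum of finite-range pair potentials that do not depend on $N$. Two reactants
that meet bind with a probability of order one. Each reactant has of order one encounters per
unit time, which is the diffusion-limited scaling of Smoluchowski.

To illustrate the result, consider the reaction $A+B\rightleftarrows C$ with binding kernel $K$
and dissociation parameter $\mu$. Let $G$ be the Gibbs measure of the infinite bath, let
$W_s(x)$ be the energy of a molecule of species $s$ inserted at $x$, and let
$Z_s=\E_Ge^{-W_s(0)}$. We prove that the concentration fields converge to the solution of
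\begin{equation}\label{abc}
\begin{gathered}
\partial_t\rho_A=\hat D_A\Delta\rho_A-j,\qquad
\partial_t\rho_B=\hat D_B\Delta\rho_B-j,\qquad
\partial_t\rho_C=\hat D_C\Delta\rho_C+j,\\
j=q\Big(\frac{\rho_A\rho_B}{Z_AZ_B}-\mu\frac{\rho_C}{Z_C}\Big).
\end{gathered}
\end{equation}
Here $\hat D_s$ is the self-diffusion coefficient of species $s$ in the bath. The constant $q$
is a capacity for an $A$ at $x$, a $B$ at $y$ and infinitely many crowders $p\in\eta$:
\begin{equation}\label{cap}
q=\inf_v\int_{\R^3}\E_G\Big[m\Big(D_A|\nabla_xv|^2+D_B|\nabla_yv|^2
+D_0\sum_{p\in\eta}|\nabla_pv|^2\Big)+\kappa(1-v)^2\Big]_{x=0}dy .
\end{equation}
In this formula $m=e^{-W_A(x)-W_B(y)}$ and $\kappa=K(y-x)\min\{m,e^{-W_C((x+y)/2)}\}$, and the
infimum is over smooth, translation invariant, local functions $v(x,y,\eta)$.
Theorem~\ref{main} treats general networks.

Without crowders, limits in this scaling go back to Lang and Nguyen \cite{LN}, Sznitman
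\cite{Sz}, and Hammond and Rezakhanlou \cite{HR}, who treat coagulation and annihilation. There
the particles move independently between reactions, and the rate constant comes from an
elliptic problem in the separation of a pair. For a single non-reacting molecule in an
interacting bath, the invariance principle is due to \cite{KV,DFGW,Os}. We are not aware of an
earlier derivation of reaction kinetics from Brownian particles in an interacting medium of
positive density.

Two difficulties arise. First, the current of a reactant species is not of gradient type. We
follow the general plan of the non-gradient method \cite{Va,Qu,KL}, which normally rests on a
spectral gap. Here the gap is replaced by convolution in the position of the reactant, for
which ergodicity of $G$ is enough. This step needs a density theorem for local functions, in
the spirit of the uniqueness results \cite{Fr,KOT}. We prove it with the averaged conditional
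expectations used by Giunti, Gu and Mourrat \cite{GGM} for Poisson measures.

Second, the correlation bounds used in \cite{HR} are not available, because the reactants
interact through the bath. Entropy bounds on the one-time laws do not by themselves prevent
close pairs from concentrating in rare crowder configurations. We therefore add an independent
Poisson clock and classify each binding by the last event before it. Bindings with an atypical
past are, after time reversal, dissociations with an atypical future, and these can be counted.
The remaining bindings are evaluated by an energy estimate and a Newtonian potential estimate.
The energy estimate uses a feature of three dimensions: in microscopic units, the Fisher
information of the \emph{whole} system tends to zero.

The model has restrictions. Reactants exert no direct force on each other, their potentials
with the crowders are bounded, and the bath is macroscopically at equilibrium. Each
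dissociation must be the reverse of a binding, and exchange reactions must be modeled through
an intermediate complex. We obtain no rate of convergence.

Section~\ref{S2} fixes notation, Section~\ref{S3} describes the process, and Section~\ref{S4}
lists the assumptions. Section~\ref{S5} states the main result and gives examples.
Section~\ref{S6} studies the cell problems, and Section~\ref{S7} proves the theorem. The
appendix contains the density theorem.

\section{Notations and preliminary definitions}\label{S2}

Let $\T_N=(\R/N\mathbb Z)^3$ and $\T=\T_1$. Reactant species form a finite set $\cS$. Species
$s$ has mass $M_s>0$ and diffusivity $D_s>0$, and crowders have diffusivity $D_0>0$. A
configuration $\omega$ consists of a set $\eta\subset\T_N$ of crowders, at mutual distances
greater than $1$, and finitely many reactants $(s_i,x_i)$. We write $\omega\setminus i$ for
$\omega$ with reactant $i$ removed. The energy is
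\[
H(\omega)=\sum_{\{p,p'\}\subset\eta}U(p-p')+\sum_iW_{s_i}(x_i),\qquad
W_s(x)=\sum_{p\in\eta}U_s(x-p).
\]
The concentration fields are the measures on $\T$ given by
\[
\pi^N_s(t)=\frac1N\sum_{i:\,s_i=s}\delta_{x_i(t)/N}.
\]
We fix a smooth radial probability density $k$ supported in the unit ball, and set
$k_\ell=\ell^{-3}k(\cdot/\ell)$. Constants $C,c_0,c_1$ may depend on the model, the time
horizon and a test function, but never on $N$. Subscripts on $C$ indicate further dependence.

The cell problems concern $n\in\{1,2\}$ reactants in an infinite bath $\eta\subset\R^3$ with
the law $G$ of Assumption~\ref{A2}. The reactants are at $x$, or at $x$ and $y$, and we write
$w=y-x$.

\begin{definition}
A function of the reactant positions and of $\eta$ is \emph{stationary} if it is invariant
under their simultaneous translation. For such a function we put
\[
\int v=\E_G\,v(0,\eta)\quad(n=1),\qquad \int v=\int_{\R^3}\E_G\,v(0,w,\eta)\,dw\quad(n=2).
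\]
It is \emph{local} if, for some $R$, it does not depend on the crowders outside $B_R(x)$ and,
when $n=2$, vanishes for $|w|>R$. Let $\cC$ be the space of local functions that are smooth,
with bounded derivatives, in the position of every particle.
\end{definition}

Local functions also make sense on $\T_N$ for large $N$. A \emph{field} $\xi$ assigns a vector
$\xi_q\in\R^3$ to each particle $q$, reactant or crowder, in a stationary way. We write
$\xi\cdot\xi'=\sum_q\xi_q\cdot\xi'_q$, and $D\xi$ is the field $(D_q\xi_q)_q$. The norms
$\|\cdot\|$ are those of $L^2$ with respect to $\int$.

\begin{definition}
A \emph{test current} is a smooth local field $J$ such that, for some $R$, $J_p=0$ whenever the
crowder $p$ is outside $B_R(x)$ or within distance $1+1/R$ of another crowder. Its divergence is
\[
\dv J=\sum_q\nabla_q\cdot J_q-\sum_{p\in\eta}J_p\cdot\sum_{p'\ne p}\nabla U(p-p').
\]
The space $H^1$ consists of the $v\in L^2$ for which there is a field $\nabla v\in L^2$ with
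$\int v\dv J=-\int\nabla v\cdot J$ for all test currents $J$.
\end{definition}

Gibbs measures at activity $\mathfrak z$ are characterized by the Georgii--Nguyen--Zessin
equation
\begin{equation}\label{gnz}
\E_G\sum_{p\in\eta}F(p,\eta\setminus p)
=\mathfrak z\int\E_G\big[e^{-\sum_{p'\in\eta}U(p-p')}F(p,\eta)\big]dp .
\end{equation}
By \eqref{gnz}, $v\in H^1$ means that $v\in L^2$ is weakly differentiable in each position, for
almost every value of the others, with gradient in $L^2$. In particular $\cC\subset H^1$, and
the usual product and truncation rules hold.

\section{Generator and process level description}\label{S3}

For a vector field $Y$ on the configurations in $\T_N$, put
$\dv_HY=\sum_q(\nabla_q\cdot Y_q-Y_q\cdot\nabla_qH)$. The diffusion \eqref{sde} has generator
$N^2\dv_H(D\nabla\,\cdot)$. Three kinds of reaction are added to it. Each is accepted with the
Fr\"ohner--No\'e probability $\min\{1,e^{-\Delta H}\}$, where $\Delta H$ is the change of energy.

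\begin{enumerate}[(i)]
\item \emph{Binding.} An unordered pair $\{(a,x),(b,y)\}$ is proposed to become
$(c,(x+y)/2)$ at rate $N^2K^c_{ab}(y-x)$.
\item \emph{Dissociation.} For each ordered pair $(a,b)$ of species, $(c,z)$ is proposed to
become $\{(a,z-w/2),(b,z+w/2)\}$ at rate $\frac12\mu^c_{ab}K^c_{ab}(w)\,dw$.
\item \emph{Conversion.} A reactant $(a,x)$ is proposed to become $(b,x)$ at rate $\nu_{ab}$.
\end{enumerate}
The factor $N^2$ in (i) is the same change of time scale as in \eqref{sde}. For a pair of
species $(a,b)$, we use throughout the notation
\begin{equation}\label{kappa}
m=e^{-W_a(x)-W_b(y)},\qquad
\kappa^c=K^c_{ab}(w)\min\{m,e^{-W_c((x+y)/2)}\},\qquad \kappa=\sum_c\kappa^c .
\end{equation}
Thus the pair binds into $c$ at rate $N^2\kappa^c/m$, and a molecule $c$ creates ordered pairs
of species $(a,b)$ at rate $\mu^c_{ab}e^{W_c}\kappa^c\,dw$. For a single reactant of species $s$
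we write $m=e^{-W_s(x)}$.

\section{Assumptions for the kinetic limit}\label{S4}

\begin{assumption}[Potentials]\label{A1}
The potentials $U$ and $U_s$ are radial and vanish for $|x|\ge r_0$. Each $U_s$ is smooth. We
have $U(x)=+\infty$ exactly when $|x|\le1$, and $e^{-U/2}\in C^\infty(\R^3)$.
\end{assumption}

No sign or smallness is imposed. Because of the hard core, $W_s$ and its derivatives are
bounded, so $m$ is bounded above and below. Since $e^{-U(x)}\le C(|x|-1)^2$, the set where two
crowders touch has zero capacity. Hence the diffusion never reaches it, and the domain of the
Dirichlet form consists of all weakly differentiable $L^2$ functions of finite energy
\cite{FOT}.

\begin{assumption}[No phase coexistence]\label{A2}
At the activity $\mathfrak z>0$, the potential $U$ has exactly one translation invariant Gibbs
measure $G$.
\end{assumption}

Then $G$ is ergodic under translations and invariant under rotations. The assumption holds for
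small $\mathfrak z$ \cite{Ru}. If $U\ge0$, it holds whenever
$\mathfrak z\int(1-e^{-U})\,dx<e$ \cite{MP}.

\begin{assumption}[Reactions]\label{A3}
The kernels $K^c_{ab}\ge0$ are bounded, measurable and supported in $B_{r_0}$, with
$K^c_{ab}(w)=K^c_{ba}(-w)$. They vanish unless $M_c=M_a+M_b$. The constants
$\mu^c_{ab}=\mu^c_{ba}\ge0$ and $\nu_{ab}\ge0$ are arbitrary, except that $\nu_{ab}=0$ unless
$a\ne b$ and $M_a=M_b$.
\end{assumption}

Irreversible binding and driven cycles are therefore allowed. Let $G_N$ be the grand canonical
Gibbs measure of the crowders on $\T_N$ at activity $\mathfrak z$. Let $\Pi_0$ be the product of
$G_N$ and independent Poisson processes of intensity $N^{-2}$, one for each species. We write
$\Ent$ for relative entropy.

\begin{assumption}[Initial data]\label{A4}
There is $C_\circ$ such that $\sum_iM_{s_i}\le C_\circ N$ almost surely at time $0$, and
$\Ent(\operatorname{Law}(\omega_0)\,|\,\Pi_0)\le C_\circ N$. Moreover
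$\pi^N_s(0)\to\rho^0_s\,dx$ weakly in probability, with $\rho^0_s\in L^\infty(\T)$.
\end{assumption}

For example, one may sample the crowders from $G_N$, and independently place
$\lfloor N\int\rho_s^0\rfloor$ reactants of species $s$ with density proportional to
$\rho^0_s(\cdot/N)$.

\section{Kinetic limit and examples}\label{S5}

We first define the coefficients. With $n=1$, let $e_l$ be the field whose $x$-component is the
$l$th basis vector and whose other components vanish. Set
\begin{equation}\label{Dhat}
Z_s=\int e^{-W_s},\qquad p_{ab}=\int\min\{e^{-W_a},e^{-W_b}\},\qquad
\hat D_s=\frac1{Z_s}\inf_{F\in\cC}\int m\,(e_1+\nabla F)\cdot D(e_1+\nabla F).
\end{equation}
Taking $F=0$, and using $\int\nabla_xF=0$ with the Cauchy--Schwarz inequality, gives
\[
D_s\Big/\Big(Z_s\int e^{W_s}\Big)\le\hat D_s\le D_s .
\]

With $n=2$, fix a pair $(a,b)$ and $\lambda>0$. Let $u^c_\lambda\in H^1$ be the Lax--Milgram
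solution of
\begin{equation}\label{cell}
\int\big[(\lambda m+\kappa)u^c_\lambda v+m\nabla u^c_\lambda\cdot D\nabla v\big]
=\int\kappa^cv\qquad\text{for all }v\in H^1 .
\end{equation}
By Lemma~\ref{pair}, $u^c_\lambda$ increases to a limit $u^c$ as $\lambda\downarrow0$. One
should think of $u^c$ as the probability that the pair eventually binds into $c$. Define
\begin{equation}\label{qdef}
q^{cc'}_{ab}=\int\kappa^{c'}u^c,\qquad q^c_{ab}=\int\kappa^c\Big(1-\sum_{c'}u^{c'}\Big).
\end{equation}
In terms of the activities $\hat\rho_s=\rho_s/Z_s$, the limiting system on $\T$ is
\begin{equation}\label{pde}
\begin{aligned}
\partial_t\rho_s&=\hat D_s\Delta\rho_s
+\frac12\sum_{a,b,c}(\delta_{sc}-\delta_{sa}-\delta_{sb})\,j^c_{ab}
+\sum_ap_{as}\big(\nu_{as}\hat\rho_a-\nu_{sa}\hat\rho_s\big),\\
j^c_{ab}&=q^c_{ab}\big(\hat\rho_a\hat\rho_b-\mu^c_{ab}\hat\rho_c\big)
+\sum_{c'}q^{cc'}_{ab}\big(\mu^{c'}_{ab}\hat\rho_{c'}-\mu^c_{ab}\hat\rho_c\big).
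\end{aligned}
\end{equation}

\begin{theorem}[Kinetic limit in a crowded medium]\label{main}
Under Assumptions~\ref{A1}--\ref{A4}, the system \eqref{pde} with initial data $\rho^0$ has a
unique weak solution $\rho$ that is bounded on $[0,T]\times\T$ for every $T$. For all
$s\in\cS$, $t\ge0$ and $\varphi\in C(\T)$,
\[
\lim_{N\to\infty}\E\Big|\langle\varphi,\pi^N_s(t)\rangle-\int_\T\varphi(x)\rho_s(t,x)\,dx\Big|=0 .
\]
\end{theorem}

\begin{example}
For $A+B\rightleftarrows C$, the system \eqref{pde} is \eqref{abc}. Indeed, $u_\lambda$
minimizes $\int[\lambda mv^2+m\nabla v\cdot D\nabla v+\kappa(1-v)^2]$, and the minimum equals
$\int\kappa(1-u_\lambda)$. Letting $\lambda\downarrow0$ and using Lemma~\ref{dense} gives
\eqref{cap}. The rate constants are
\[
k_{\rm on}=\frac q{Z_AZ_B},\qquad k_{\rm off}=\frac{\mu q}{Z_C}.
\]
Crowding thus multiplies the equilibrium constant by $Z_C/(Z_AZ_B)$, as predicted by the
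thermodynamic theory \cite{ZRM}. The mobilities enter both rates through the single factor $q$.
If all $U_s$ vanish and $K=K_0\one_{B_r}$, then \eqref{cap} reduces to Doi's formula
$q=4\pi\bar Dr(1-\theta^{-1}\tanh\theta)$, where $\bar D=D_A+D_B$ and
$\theta=r\sqrt{K_0/\bar D}$.
\end{example}

\begin{example}
Suppose that $A$ and $B$ can form two complexes $C$ and $C'$, and that there are no
conversions. The limit nevertheless contains the reaction $C\to C'$, with rate constant
$\mu^C_{AB}q^{CC'}_{AB}/Z_C$. It arises when $C$ dissociates and the fragments rebind in the
other way before they separate. Gopich and Szabo \cite{GS} predicted such new channels for
uncrowded solutions. Here they have positive rates for every admissible bath, by
Remark~\ref{pos}.
\end{example}

\section{The cell problems}\label{S6}

The following lemma is proved in the appendix.

\begin{lemma}\label{dense}
For $n=1$ and $n=2$, the space $\cC$ is dense in $H^1$.
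\end{lemma}

\begin{lemma}\label{divfree}
Let $n=1$, $s\in\cS$ and $\eps>0$. For $l=1,2,3$ there are $F^l\in\cC$ and test currents $J^l$
such that
\[
\dv J^l=0,\qquad \|mD(e_l+\nabla F^l)-J^l\|\le\eps,\qquad
\Big|\int J^l\cdot e_{l'}-Z_s\hat D_s\delta_{ll'}\Big|\le\eps .
\]
\end{lemma}

\begin{proof}
Let $\xi^l$ minimize $\int m\,\xi\cdot D\xi$ over $e_l+\overline{\nabla\cC}$. Then $mD\xi^l$ is
orthogonal to $\nabla\cC$. By rotation invariance,
$\int mD\xi^l\cdot e_{l'}=\int mD\xi^l\cdot\xi^{l'}=Z_s\hat D_s\delta_{ll'}$. It therefore
suffices to prove that the divergence-free test currents are dense in $(\nabla\cC)^\perp$.
Equivalently, we show that a field $\xi\in L^2$ orthogonal to all of them lies in
$\overline{\nabla\cC}$.

Convolutions act on $x$ with $\eta$ fixed, and they commute with $\dv$. The kernel
$\Gamma_\ell=\nabla\Delta^{-1}(\delta_0-k_\ell)$ is integrable, and it is supported in $B_\ell$
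by Newton's theorem. If $J$ is a test current, then
\[
J-k_\ell*J-\Gamma_\ell*\dv J
\]
is a divergence-free test current, where the last term has only an $x$-component. Hence
\[
\int(\xi-k_\ell*\xi)\cdot J=-\int v_\ell\dv J,\qquad
v_\ell(x,\eta)=-\int_{\R^3}\Gamma_\ell(x'-x)\cdot\xi_x(x',\eta)\,dx' .
\]
So $v_\ell\in H^1$ with $\nabla v_\ell=\xi-k_\ell*\xi$. By Lemma~\ref{dense}, this field lies in
$\overline{\nabla\cC}$.

It remains to show that $k_\ell*\xi\to0$. Since $\dv e_l=0$, the component $\xi_x$ has mean zero,
and the ergodic theorem gives $k_\ell*\xi_x\to0$. Suppose that the crowder components are
bounded and vanish beyond a fixed distance from $x$. After convolution they are of size
$O(\ell^{-3})$ on $O(\ell^3)$ crowders, so their squared norm is $O(\ell^{-3})$. Such fields
are dense and convolution is a contraction, which completes the proof.
\end{proof}

\begin{lemma}\label{pair}
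Let $n=2$ and fix $(a,b)$.
\begin{enumerate}[(i)]
\item We have $u^c_\lambda\ge0$ and $\sum_cu^c_\lambda\le1$, and $u^c_\lambda$ increases as
$\lambda$ decreases.
\item There is $c_1>0$ such that
$\lambda\int(u^c_\lambda)^2e^{2c_1\sqrt\lambda|w|}\to0$ as $\lambda\to0$.
\item We have $q^{cc'}_{ab}=q^{c'c}_{ab}$, $\int\kappa^c=q^c_{ab}+\sum_{c'}q^{cc'}_{ab}$, and
$\lambda\int mu^c_\lambda\to q^c_{ab}$ as $\lambda\to0$.
\item For $\lambda,\eps>0$ there are $u'\in\cC$ and a test current $J'$ with
\[
\|u'-u^c_\lambda\|+\|(\lambda m+\kappa)u'-\kappa^c-\dv J'\|+\|mD\nabla u'-J'\|\le\eps .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), test the corresponding equations with $(u^c_\lambda)_-$, with
$(\sum_cu^c_\lambda-1)_+$, and with $(u^c_{\lambda'}-u^c_\lambda)_+$ for $\lambda'>\lambda$.

For (ii), write $u_\lambda=u^c_\lambda$. Test \eqref{cell} with
$u_\lambda e^{4c_1\sqrt\lambda\min(|w|,r)}$ and let $r\to\infty$. If $c_1$ is small, Young's
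inequality gives, for $\lambda\le1$,
\begin{equation}\label{agmon}
\int\big(\lambda u_\lambda^2+|\nabla u_\lambda|^2\big)e^{4c_1\sqrt\lambda|w|}\le C .
\end{equation}
Testing the equations for $u_\lambda$ and $u_{2\lambda}$ against each other gives
\[
\lambda\int mu_{2\lambda}^2\le\lambda\int mu_\lambda u_{2\lambda}
=\int\kappa^c(u_\lambda-u_{2\lambda})\longrightarrow0 .
\]
Now (ii) follows from the Cauchy--Schwarz inequality.

The symmetry of \eqref{cell} gives $\int\kappa^{c'}u^c_\lambda=\int\kappa^cu^{c'}_\lambda$. By
\eqref{agmon} we may test with cutoffs in $w$ that increase to $1$, and this gives
$\lambda\int mu^c_\lambda=\int\kappa^c-\int\kappa u^c_\lambda$. These two identities prove
(iii).

By the definition of $H^1$, the orthogonal complement of $\{(\dv J,J)\}$ is
$\{(v,\nabla v):v\in H^1\}$. Equation \eqref{cell} says that
$((\lambda m+\kappa)u_\lambda-\kappa^c,\,mD\nabla u_\lambda)$ is orthogonal to the latter space.
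It is therefore a limit of pairs $(\dv J,J)$. Together with Lemma~\ref{dense}, this proves (iv).
\end{proof}

\begin{remark}\label{pos}
If $K^c_{ab}$ and $K^{c'}_{ab}$ have positive integrals, then $q^c_{ab}>0$ and
$q^{cc'}_{ab}>0$. Indeed, an invariant set of the Dirichlet form in \eqref{cell} cannot depend
on $(x,y)$, so it is trivial by ergodicity. The resolvent $R_\lambda$ is thus positivity
improving, and $u^c>0$ almost everywhere. The resolvent identity shows that
$\chi=1-\sum_cu^c$ satisfies $\chi\ge\lambda R_\lambda\chi$. Hardy's inequality in $y$ and
\eqref{agmon} give $\int(1-\chi)^2|w|^{-2}<\infty$. Hence $\chi\not\equiv0$, and so $\chi>0$
almost everywhere.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{S7}

Fix $T$, and let $\PP$ be the law of the process on $[0,T]$. Mass is conserved, so the process
stays in $\Omega_N=\{\sum_iM_{s_i}\le C_\circ N\}$, where there are at most $CN$ reactants.
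Subsections~\ref{ss1} and~\ref{ss2} contain the entropy and local equilibrium estimates.
Subsection~\ref{ss3} identifies the transport term, and Subsection~\ref{ss4} proves tightness.
Subsection~\ref{ss5} identifies the binding term, and Subsection~\ref{ss6} concludes.

\subsection{Entropy estimates}\label{ss1}

Let $\Pi$ be the probability measure with density proportional to $\exp(-\sum_iW_{s_i}(x_i))$
with respect to $\Pi_0$. The Mecke formula gives
\begin{equation}\label{mecke}
\Pi\Big(\sum_{i:\,s_i=s}F(x_i,\omega\setminus i)\Big)
=N^{-2}\int_{\T_N}\Pi\big(e^{-W_s(x)}F(x,\omega)\big)\,dx .
\end{equation}
The \emph{reference dynamics} has the same diffusion and bindings as our model. It has all
$\mu^c_{ab}=1$, and $\nu_{ab}=1$ whenever $a\ne b$ and $M_a=M_b$. By \eqref{kappa} and
\eqref{mecke} it is reversible with respect to $\Pi$. Let $\PP^\eq$ be its stationary law. Its
Dirichlet form dominates $\cD(\psi)=N^2\Pi(\nabla\psi\cdot D\nabla\psi)$.

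We use two standard facts \cite[Appendix 1]{KL}. The first is the entropy inequality
$\E X\le\Ent(\PP|\PP^\eq)+\log\E^\eq e^X$. The second is the Feynman--Kac bound: for bounded $V$,
\[
\log\E^\eq\exp\int_0^tV(\omega_r)\,dr\le t\sup\{\Pi(V\psi^2)-\cD(\psi):\Pi(\psi^2)=1\}.
\]
Let $f$ be the density with respect to $\Pi$ of the time-averaged law of our process, so that
$\E\int_0^TF(\omega_r)\,dr=T\,\Pi(fF)$.

\begin{lemma}\label{entropy}
Let $t\le T$.
\begin{enumerate}[(i)]
\item The expected number of reactions in $[0,T]$, the entropy $\Ent(\PP|\PP^\eq)$ and the
energy $\cD(\sqrt f)$ are all at most $CN$.
\item Let $V$ and $B\ge0$ be bounded, and let $\theta>0$. Suppose that
$|\Pi(V\psi^2)|\le\theta\cD(\psi)+\Pi(B\psi^2)$ for all $\psi$ supported in $\Omega_N$. Then
$\E|\int_0^tV\,dr|\le C\theta N+\E\int_0^tB\,dr$.
\item For a smooth vector field $Y$ with bounded derivatives,
\[
\E\Big|\int_0^tN^2\dv_HY\,dr\Big|\le C\big(N\,\Pi(fN^2|Y|^2)\big)^{1/2}.
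\]
\end{enumerate}
\end{lemma}

\begin{proof}
Dissociations and conversions occur at total rate at most $CN$. Each binding lowers the number
of reactants, so the number of bindings is at most $CN$ plus the number of dissociations. On
$\Omega_N$ we have $|\log(d\Pi/d\Pi_0)|\le CN$, so the initial entropy relative to $\Pi$ is at
most $CN$. The two dynamics differ only by bounded factors in rates whose total is at most
$CN$. The Girsanov formula for jump rates then gives the entropy bound.

For bounded $V$, the two standard facts give
\[
\Pi(fV)-\sup_\psi\{\Pi(V\psi^2)-\cD(\psi)\}\le CN/T .
\]
The map $f\mapsto\cD(\sqrt f)$ is convex and lower semicontinuous on $L^1(\Pi)$. Hence the
supremum of the left side over $V$ equals $\cD(\sqrt f)$, which proves (i).

For (ii), set $V=B=0$ outside the invariant set $\Omega_N$. The Feynman--Kac bound for
$(\pm V-B)/\theta$ gives $\E^\eq\exp\big((|\int V|-\int B)/\theta\big)\le2$. Now apply the
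entropy inequality.

For (iii), suppose first that $Y$ vanishes near crowder contacts. Integration by parts gives
the hypothesis of (ii) with $V=N^2\dv_HY$ and $B=CN^2|Y|^2/\theta$, and we optimize over
$\theta$. In general, multiply $Y$ by cutoffs and use Fatou's lemma. This is possible because
each path stays at a positive distance from the contact set.
\end{proof}

\subsection{Local equilibrium}\label{ss2}

\begin{lemma}\label{bath}
If $F(x,\eta)$ is bounded, measurable and local, then
$N^{-3}\int_{\T_N}\Pi(fF(x,\eta))\,dx\to\int F$.
\end{lemma}

\begin{proof}
Let $Q_N$ be the crowder marginal of $f\Pi$, averaged over translations. By convexity,
$\Ent(Q_N|G_N)\le CN$. Its entropy relative to the unit Poisson process is then at most $CN^3$.
By superadditivity, its restriction to any fixed box has bounded entropy. Along subsequences,
$Q_N$ therefore converges on all bounded measurable local functions to a translation invariant
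law.

Fix a box, and let $F'$ be $F(0,\cdot)$ minus its Gibbs conditional expectation given the
exterior of the box. Take of order $N^3$ well separated translates of $F'$. Under $G_N$ they are
independent and centered, given the exterior of the translated boxes. Hoeffding's inequality
and the entropy inequality give $|Q_N(F')|\le C(\theta+\theta^{-1}N^{-2})$ for every $\theta>0$.
So each limit satisfies the DLR equations, and it equals $G$ by Assumption~\ref{A2}.
\end{proof}

We need the law of the system with one or two reactants removed. Put $f_0=f$ and
\[
f_{n+1}(\omega)=\sum_sN^{-3}\int_{\T_N}f_n(\omega\cup(s,x))\,dx .
\]
By \eqref{mecke}, for $F\ge0$ and up to constant factors in both directions,
\begin{equation}\label{palm}
\Pi(f_{n+1}F)\asymp\Pi\Big(f_n\,N^{-1}\sum_iF(\omega\setminus i)\Big).
\end{equation}
Let $N^2\Lambda(\omega)$ be the total reaction rate, for either of the two dynamics. Its
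unimolecular part is at most $CN$ on $\Omega_N$, and its binding part decreases when a reactant
is removed. We combine Lemmas~\ref{entropy}(i) and~\ref{bath} with \eqref{palm}, using the
Cauchy--Schwarz inequality for the gradient. For $n\le2$ and bounded local $F\ge0$, this gives
\begin{equation}\label{weights}
\Pi\big(|\nabla\sqrt{f_n}|^2\big)+\Pi(f_n\Lambda)\le\frac CN,\qquad
\limsup_NN^{-3}\int_{\T_N}\Pi(f_nF(x,\eta))\,dx\le C\int F .
\end{equation}

\begin{lemma}[Rare sets]\label{rare}
Let $0\le g(x,\omega)\le1$ be measurable, and put $\bar g(\omega)=N^{-3}\int_{\T_N}g(x,\omega)\,dx$
and $I=N^{-1}\Pi\big(f\sum_ig(x_i,\omega\setminus i)\big)$.
\begin{enumerate}[(i)]
\item If $\bar g\le\theta$ on $\Omega_N$, then $I\le C\theta^{2/3}$.
\item In general, $I\le C\,\Pi(f_1\bar g)^{2/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\omega$ and $s$, and let $\psi(x)=\sqrt f(\omega\cup(s,x))$. The H\"older and Sobolev
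inequalities on $\T_N$ give
\[
\int g\psi^2\le(\theta N^3)^{2/3}\|\psi\|_{L^6}^2\le C\theta^{2/3}\int\big(N^2|\nabla\psi|^2+\psi^2\big).
\]
By \eqref{mecke}, $NI\le C\theta^{2/3}(\cD(\sqrt f)+N)$, which proves (i). For (ii), apply (i) to
$g\one_{\{\bar g\le\theta\}}$. By \eqref{palm} the remainder is at most $C\Pi(f_1\bar g)/\theta$.
Optimize over $\theta$.
\end{proof}

\begin{lemma}[Local equilibrium]\label{loceq}
Let $A$ be bounded, measurable and local, and put $\langle A\rangle_s=Z_s^{-1}\int e^{-W_s}A$.
For smooth $\varphi$,
\[
\Pi\Big(f\,\Big|N^{-1}\sum_{i:\,s_i=s}\varphi(x_i/N)\big(A(x_i,\eta)-\langle A\rangle_s\big)\Big|\Big)
\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
The function $B=e^{-W_s}(A-\langle A\rangle_s)$ has mean zero. The function $B-k_r*B+k_\ell*B$ is
local and uniformly bounded. It tends to $0$ in $L^1$ as $r\to0$ and $\ell\to\infty$, by
ergodicity. By Lemma~\ref{rare}(ii) and \eqref{weights}, we may therefore replace $B$ by
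$(k_r-k_\ell)*B=\nabla_x\cdot E$. Here $E=(\Gamma_\ell-\Gamma_r)*B$ is bounded and smooth in $x$.

The quantity to be estimated is now
$S=N^{-1}\sum_i\varphi(x_i/N)e^{W_s(x_i)}\nabla\cdot E(x_i)$. It is bounded, and
$|\nabla_{x_i}S|\le C/N$. Integrating by parts in each $x_i$ gives
\[
\Pi(fS^2)\le\frac CN\,\Pi\Big(\sum_i\sqrt f\,|\nabla_{x_i}\sqrt f|\Big)+\frac CN .
\]
This tends to $0$ by \eqref{weights}.
\end{proof}

\subsection{The transport term}\label{ss3}

For smooth $\varphi$, let $\mathcal R^N_s(t,\varphi)$ be the sum of the jumps of
$\langle\varphi,\pi^N_s\rangle$ during $[0,t]$.

\begin{proposition}\label{transport}
For each $t\le T$, the following quantity tends to $0$ in $L^1(\PP)$:
\[
\langle\varphi,\pi^N_s(t)\rangle-\langle\varphi,\pi^N_s(0)\rangle
-\hat D_s\int_0^t\langle\Delta\varphi,\pi^N_s(r)\rangle\,dr-\mathcal R^N_s(t,\varphi).
\]
\end{proposition}

\begin{proof}
Take $F^l$ and $J^l$ from Lemma~\ref{divfree}. These are built for a single reactant, so we
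switch them off when another reactant is near. Let
\[
\upsilon(w)=\sum_{z\in\mathbb Z^3}(1+|w+Nz|^2)^{-2},\qquad
\chi_i=\chi\Big(\Theta\sum_{j\ne i}\upsilon(x_i-x_j)\Big).
\]
Here $0\le\chi\le1$ is smooth, and equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Note that
$|\nabla\upsilon|\le2\upsilon$. Choose $\Theta=\Theta(\eps)$ so large that, when the argument of
$\chi$ is at most $2$, no other reactant is within distance $2R+r_0$ of $x_i$. Here $R$ bounds
the ranges of $F^l$ and $J^l$.

Let $n^*$ be the number of $i$ for which the argument of $\chi$ is at least $1$. For fixed
$\omega$, the set of $x$ with $\Theta\sum_j\upsilon(x-x_j)\ge1$ has volume fraction at most
$C_\eps N^{-2}$. Lemma~\ref{rare}(i) gives
\begin{equation}\label{nstar}
\Pi(fn^*)\le C_\eps N^{-1/3}.
\end{equation}

With sums over $l$ and over the reactants of species $s$, define
\[
\Psi=\sum_i\varphi(x_i/N)+\frac1N\sum_{i,l}\partial_l\varphi(x_i/N)\chi_iF^l(x_i,\eta),\qquad
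Y=\frac1N\sum_{i,l}\partial_l\varphi(x_i/N)\chi_i\frac{J^l}m(x_i,\eta).
\]
The reactants in the support of their cutoff are separated, so $\sum\upsilon(x_i-x)$ over them
is bounded uniformly in $x$. Consequently a reaction changes the second sum in $\Psi$ by at most
$C_\eps/N$. The Schur test also gives $|\sum_i\theta_i\nabla\chi_i|^2\le C_\eps n^*$ whenever
$|\theta_i|\le1$. It follows that $N^2|\nabla\Psi|^2\le C_\eps N$ and
\[
N^2|D\nabla\Psi-Y|^2\le C\sum_{i,l}\big|mD(e_l+\nabla F^l)-J^l\big|^2(x_i,\eta)+C_\eps(n^*+N^{-1}).
\]
By Lemmas~\ref{loceq} and~\ref{entropy}(iii),
\[
\limsup_NN^{-1}\E\Big|\int_0^tN^2\dv_H(D\nabla\Psi-Y)\,dr\Big|\le C\eps .
\]

On the support of $\chi_i$, no other reactant interacts with the crowders moved by
$J^l(x_i,\cdot)$. There $\dv_H(J^l/m)=m^{-1}\dv J^l=0$. Hence
\[
N\dv_HY=\frac1N\sum_{i,l,l'}\partial_l\partial_{l'}\varphi(x_i/N)\frac{J^l\cdot e_{l'}}m(x_i,\eta)
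+O_\eps(n^*).
\]
By \eqref{nstar} and Lemma~\ref{loceq}, this may be replaced by
$\hat D_s\langle\Delta\varphi,\pi^N_s\rangle$ with a limiting error $O(\eps)$.

Now apply It\^o's formula to $\Psi/N=\langle\varphi,\pi^N_s\rangle+O_\eps(1/N)$. The Brownian
martingale has variance $O_\eps(1/N)$. The jumps sum to $\mathcal R^N_s$, up to an error of mean
$O_\eps(1/N)$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Tightness}\label{ss4}

The fields $\pi^N(t)$ take values in a compact metrizable space $\mathcal M$ of vectors of
measures with bounded mass. By Proposition~\ref{transport} and Lemma~\ref{entropy}(i), each
$\langle\varphi,\pi^N_s\rangle$ is the sum of a process with bounded expected variation and an
error that vanishes in $L^1(dt\times\PP)$. Hence $\pi^N$ is tight in $L^1([0,T];\mathcal M)$.

The next lemma adapts the argument for systems with a triangular structure \cite{Mo,Pi}. It does
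not require the binding term to be identified.

\begin{lemma}\label{Lp}
For $1<p<\infty$, every limit point $\rho$ has densities that satisfy
$\|\rho\|_{L^p((0,T)\times\T)}\le C_p$ almost surely, with $C_p$ deterministic.
\end{lemma}

\begin{proof}
Label the species $1,2,\dots$ in order of nondecreasing mass. A binding never increases the mass
carried by the first $n$ species, and it displaces mass by $O(1/N)$ on $\T$. The other reactions
occur at a bounded rate per reactant, and their martingales have variance $O(1/N)$. So
Proposition~\ref{transport} gives, for each $n$,
\[
\sum_{s\le n}M_s(\partial_t-\hat D_s\Delta)\rho_s\le C\sum_s\rho_s=:C|\rho|
\]
in the sense of distributions, with initial data $\rho^0$. This inequality is preserved by
mollification in space, so we may assume that $\rho$ is bounded.

Put $\tilde\rho_s=\rho_s-e^{t\hat D_s\Delta}\rho^0_s$, and let $\cT_n$ be the Duhamel operator of
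$\partial_t-\hat D_n\Delta$. Applying this positive operator gives
\[
M_n\tilde\rho_n\le C\cT_n|\rho|-\sum_{s<n}M_s\big(I+(\hat D_n-\hat D_s)\Delta\cT_n\big)\tilde\rho_s .
\]
The operator $\Delta\cT_n$ is bounded on $L^p((0,t)\times\T)$, uniformly in $t\le T$
\cite[Chapter IV]{LSU}. Since $\rho_n\ge0$, induction on $n$ shows that
$y(t)=\|\rho\|^p_{L^p((0,t)\times\T)}$ satisfies
\[
y(t)\le C+C\sum_n\|\cT_n|\rho|\|^p_{L^p((0,t)\times\T)}\le C+C\int_0^ty(r)\,dr .
\]
Gr\"onwall's inequality gives a bound that does not depend on the mollification.
\end{proof}

\subsection{The binding term}\label{ss5}

Fix $(a,b,c)$, a time $t\le T$ and a smooth $\varphi$ with $0\le\varphi\le1$. Let
$N\beta^c_{ab}(t,\varphi)$ be the sum of $\varphi(x_i/N)$ over the ordered pairs $(i,j)$ of
species $(a,b)$ that bind into $c$ during $[0,t]$.

\begin{proposition}\label{binding}
We have
\[
\lim_{\delta\to0}\limsup_N\E\bigg|\beta^c_{ab}(t,\varphi)
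-\int_0^t\Big[\frac{q^c_{ab}}{Z_aZ_b}\langle\varphi\,k_\delta*\pi^N_b,\pi^N_a\rangle
+\sum_{c'}\frac{q^{cc'}_{ab}\mu^{c'}_{ab}}{Z_{c'}}\langle\varphi,\pi^N_{c'}\rangle\Big]dr\bigg|=0 .
\]
\end{proposition}

The proof uses parameters $\eps,\lambda,h\in(0,1)$, $R\ge2r_0$ and
$\delta<\min\{1/10,1/(4R)\}$. Limits are taken in the order
\begin{equation}\label{order}
N\to\infty,\quad\eps\to0,\quad\delta\to0,\quad R\to\infty,\quad\lambda\to0,\quad h\to0 .
\end{equation}
A quantity is \emph{negligible} if its mean absolute value has iterated upper limit zero. Put
$u_\lambda=u^c_\lambda$, $h_\lambda(w)=he^{-c_1\sqrt\lambda|w|}$ and $\one_R=\one_{\{|w|\le R\}}$.

Add to both dynamics an independent Poisson clock of rate $\lambda N^2$, whose rings we call
\emph{marks}. This affects neither reversibility nor the entropy bound. An \emph{event} is a mark
or a reaction anywhere in the system. Reactants have bounded drift in microscopic units. So,
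from any configuration,
\begin{equation}\label{disp}
\text{Prob(a given reactant moves farther than $r$ before the next event)}\le Ce^{-c_0\lambda r}.
\end{equation}

In this subsection $(x,y,\omega)$ denotes the configuration $\omega\cup(a,x)\cup(b,y)$. Its total
reaction rate is $N^2\Lambda$, with $\Lambda=\kappa/m+\Lambda'$, where $\Lambda'$ accounts for all
reactions other than the binding of this pair. Let $u^N(x,y,\omega)$ be the probability that the
next event is the binding of the pair into $c$. By the Feynman--Kac formula,
\begin{equation}\label{uN}
m(\lambda+\Lambda)u^N-\dv_\Pi(mD\nabla u^N)=\kappa^c
\end{equation}
weakly, where $\dv_\Pi$ is the divergence with respect to $dx\,dy\,\Pi(d\omega)$.

The first lemma compares $u^N$ with the cell problem, for a pair inserted at a uniformly chosen
location. For $n\in\{1,2\}$ write
\[
\av F=N^{-3}\iint\Pi\big(f_n(\omega)F(x,y,\omega)\big)\,dx\,dy .
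\]

\begin{lemma}\label{ghost}
Fix $\lambda$.
\begin{enumerate}[(i)]
\item Let $v$ be a bounded finite-energy solution of
$m(\lambda+\Lambda)v-\dv_\Pi(mD\nabla v)=F-\dv_\Pi J$. Suppose that $\int v^2dy$ is bounded
uniformly in $x$, $\omega$ and $N$. Then, with $C$ independent of $\lambda$,
\[
\limsup_N\av{(\lambda+\Lambda)v^2}\le C\limsup_N\av{F^2/(\lambda+\Lambda)+|J|^2}.
\]
\item For each fixed $r$, we have $\av{\one_r\Lambda'}\to0$.
\item There is a local function $u''$ with values in $[0,1]$ such that $\|u''-u_\lambda\|\le\eps$
and $\limsup_N\av{(u^N-u'')^2}\le C_\lambda\eps^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $\psi=\sqrt{f_n}$ and test with $\psi^2v$. To justify this, first truncate $\psi$ and
then remove the truncation. Young's inequality absorbs the terms containing $\nabla v$. It leaves
the claimed bound plus
\[
CN^{-3}\iint\Pi(v^2|\nabla\psi|^2)\,dx\,dy\le C\,\Pi(|\nabla\psi|^2)\sup_{x,\omega}\int v^2dy .
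\]
This tends to $0$ by \eqref{weights}.

Let $\mathfrak n(x,\omega)$ count the reactants of $\omega$ within a fixed, sufficiently large
distance of $x$. Its average over $x$ is $O(N^{-2})$. Since $\mathfrak n\le CN$, the average of
$\mathfrak n^2$ is $O(N^{-1})$. For $|w|\le r$ we have
$\Lambda'\le\Lambda(\omega)+C\mathfrak n+CN^{-2}$, so (ii) follows from \eqref{weights}.

For (iii), take $u'$ and $J'$ from Lemma~\ref{pair}(iv), and let $v=u^N-u'$. The bound on
$\int v^2dy$ holds by \eqref{disp}. The two divergences of $J'$ differ only through the forces
exerted by nearby reactants. So \eqref{uN} gives the equation in (i) with
\[
J=J'-mD\nabla u',\qquad
F=\big[\kappa^c-(\lambda m+\kappa)u'+\dv J'\big]-m\Lambda'u'+O(\mathfrak n),
\]
where the last term has bounded support in $w$. The field $J$ and the bracket are local with
norm at most $\eps$, so \eqref{weights} applies to them. The other two terms contribute nothing in
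the limit, since $(\Lambda')^2/(\lambda+\Lambda)\le\Lambda'$. Finally, let $u''$ be the truncation
of $u'$ to $[0,1]$.
\end{proof}

Define the truncated Coulomb potential
\[
\Phi(x,\omega)=\sum_i|x-x_i|^{-1}\one_{\{|x-x_i|\le4\delta N\}} .
\]
Its average over $x$ is at most $C\delta^2$. Hence
\begin{equation}\label{phi}
N^{-3}\,|\{x:\Phi(x,\omega)>\delta\}|\le C\delta\qquad\text{on }\Omega_N .
\end{equation}
Call $(x,y,\omega)$ \emph{bad} if $\Phi(x,\omega)>\delta$ or $u^N(x,y,\omega)>h_\lambda(w)$. Call a
binding \emph{regular} if both of the following hold:
\begin{itemize}
\item neither reactant has moved more than $R/4$ since the preceding event;
\item that event was either a mark at which the pair was not bad, or the dissociation that
created the pair.
\end{itemize}

\begin{lemma}\label{irregular}
Let $I$ be the number of irregular bindings of type $(a,b)\to c$ in $[0,T]$. Then $I/N$ is
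negligible.
\end{lemma}

\begin{proof}
At most one binding has no preceding event, and we ignore it. Under $\PP^\eq$ the time-reversed
path has the same law as the original path. Reversal turns each binding into a dissociation, and
the preceding event into the next event.

Let $v(x,y,\omega)$ be the probability, for the reference dynamics started just after such a
dissociation, that the path up to the next event is the reversal of an irregular one. When $a=b$
we treat the two orderings of the pair together, which costs a factor $2$. Let $v_1,v_2,\dots$ be
the values of $v$ after the successive dissociations of the reversed path. Conditioning at these
times in turn gives, for $\alpha\ge1$,
\[
\E^\eq\exp\Big(\alpha I-e^\alpha\sum_lv_l\Big)\le1 .
\]
The exponential martingale of the dissociations gives
\[
\E^\eq\exp\Big(e^\alpha\sum_lv_l-C_\alpha\int_0^T\sum_ig(x_i,\omega_r\setminus i)\,dr\Big)\le1,
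\]
where $g(z,\omega)=\int K^c_{ab}(w)\,v(z-w/2,z+w/2,\omega)\,dw$. The time integral is invariant
under reversal. Combine the two bounds by the Cauchy--Schwarz inequality, and apply the entropy
inequality and Lemma~\ref{rare}(ii) with $n=1$. This gives
\begin{equation}\label{Ibound}
\E I/N\le C/\alpha+C_\alpha\av{\kappa v}^{2/5}+1/N .
\end{equation}

By \eqref{disp}, $v\le Ce^{-c_0\lambda R/4}+v'$. Here $v'$ is the probability that, at the next
event, $|w|\le R$ and the event is either a mark at which the pair is bad or a reaction other than
the binding of the pair. Thus $v'$ solves the equation of Lemma~\ref{ghost}(i) for the reference
dynamics, with $J=0$ and $F=m\one_R(\lambda\one_{\rm bad}+\Lambda')$. The bound on $\int(v')^2dy$
again follows from \eqref{disp}. Since $\kappa\le C\Lambda$, Lemma~\ref{ghost} and \eqref{phi}
give
\[
\limsup_N\av{\kappa v'}^2\le C\limsup_N\av{\lambda\one_R\one_{\rm bad}}
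\le CR^3\delta+C\lambda\int u_\lambda^2h_\lambda^{-2}.
\]
In the last step we used $\one_{\{u^N>h_\lambda\}}\le(u^N/h_\lambda)^2$ and let $\eps\to0$ in
Lemma~\ref{ghost}(iii). The right side vanishes in the limit \eqref{order}, by
Lemma~\ref{pair}(ii). Now let $\alpha\to\infty$ in \eqref{Ibound}.
\end{proof}

The last lemma spreads the binding intensity from the microscopic scale to the scale $\delta N$.
Fix a configuration $\omega$, to which a reactant $(b,y)$ is to be added. Let $X$ be the set of
positions $x=x_i$ of its reactants of species $a$ with $\Phi(x_i,\omega\setminus i)\le\delta$. For
such $x$, put
\begin{gather*}
S_x(y)=\lambda\varphi(x/N)e^{-W_b(y)}\one_R\min\{u^N(x,y,\omega\setminus i),h_\lambda(y-x)\},\\
\sigma_1(y)=\sum_{x\in X}S_x(y),\qquad
\sigma_2(y)=\sum_{x\in X}\Big(\int S_x\Big)k_{\delta N}(y-x).
\end{gather*}

\begin{lemma}\label{spread}
There is $\vartheta=Ch+C_\lambda\delta+o(1)$, with $o(1)\to0$ as $N\to\infty$, with the following
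property. If $\vartheta\le1/16$, then for all $\omega\in\Omega_N$ and $\psi\in H^1(\T_N)$,
\[
\Big|\int(\sigma_1-\sigma_2)\psi^2\,dy\Big|\le C\sqrt\vartheta\int\big(|\nabla\psi|^2+\sigma_1\psi^2\big)dy .
\]
\end{lemma}

\begin{proof}
Let $\mathsf g$ be the Green function of $\T_N$, so that $-\Delta\mathsf g=\delta_0-N^{-3}$,
$|\mathsf g|\le C/|w|$ and $|\nabla\mathsf g|\le C/|w|^2$. Put
$P=\mathsf g*(\sigma_1-\sigma_2)=\sum_{x\in X}P_x$. We claim that $|P(y)|\le\vartheta$ for every
$y$. Note that $\int S_x\le C_\lambda$. Let $x_0\in X$ be nearest to $y$.

First, since $S_x\le C\lambda h_\lambda$, we have $|P_{x_0}|\le Ch+C_\lambda/(\delta N)$.

Next, let $x\ne x_0$ satisfy $|x-y|\le2\delta N$. Then $|x-x_0|\le2|x-y|\le4\delta N$, and the
definition of $X$ gives $|x-y|\ge1/(2\delta)\ge2R$. So
$|P_x(y)|\le C_\lambda/|x-y|\le2C_\lambda/|x-x_0|$. These terms sum to at most $2C_\lambda\delta$.

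Finally, let $|x-y|>2\delta N$. The gradient bound and the mean value property give
$|P_x(y)|\le C_\lambda\big(R/(\delta N)^2+\delta^2/N\big)$. There are at most $CN$ such terms, and
the claim follows.

Let $\mathcal I=\int(\sigma_1-\sigma_2)\psi^2=2\int\psi\nabla P\cdot\nabla\psi$. Testing
$-\Delta P=\sigma_1-\sigma_2$ with $P\psi^2$ gives
\[
\int\psi^2|\nabla P|^2\le2\vartheta\int(\sigma_1+\sigma_2)\psi^2+4\vartheta^2\int|\nabla\psi|^2 .
\]
Therefore $|\mathcal I|\le2\sqrt\vartheta\int(\sigma_1+\sigma_2)\psi^2+5\sqrt\vartheta\int|\nabla\psi|^2$.
Since $\int\sigma_2\psi^2\le\int\sigma_1\psi^2+|\mathcal I|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{binding}]
\emph{Step 1: decomposition by the preceding event.}
Define two sums. For each mark in $[0,t]$ whose next event is the binding of an ordered pair
$(a,x),(b,y)$ into $c$, add to $A_1$ the weight
\[
\varphi(x/N)\,\one_R\,\one_{\{\Phi\le\delta\}}\min\{1,h_\lambda/u^N\},
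\]
evaluated at the mark. For each dissociation in $[0,t]$ that creates an ordered pair
$(a,x),(b,y)$ whose binding into $c$ is the next event, add $\varphi(x/N)$ to $A_2$.

A regular binding has the same weight in $A_1+A_2$ as in $N\beta^c_{ab}$, up to $O(R/N)$. At most
one binding after time $t$ is counted. By Lemma~\ref{irregular}, $\beta^c_{ab}-(A_1+A_2)/N$ is
negligible.

The terms of $A_1$ and $A_2$ are nonnegative and bounded, and their expected total is at most
$CN$. Replace each term by its conditional expectation at the earlier event, which inserts the
factor $u^N$. Then replace the sums over marks and dissociations by their compensators. Both steps
produce martingales of variance at most $CN$. So, up to errors of mean $O(\sqrt N)$,
\begin{align*}
A_1&\approx\int_0^tB_1\,dr,\qquad\text{where }
B_l=N^2\sum_{j:\,s_j=b}e^{W_b(x_j)}\sigma_l(x_j;\omega\setminus j)\quad(l=1,2),\\
A_2&\approx\int_0^t\sum_{c'}\mu^{c'}_{ab}\sum_{i:\,s_i=c'}e^{W_{c'}(x_i)}
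\int\varphi\Big(\frac{x_i-w/2}N\Big)(\kappa^{c'}u^N)\Big(x_i-\frac w2,x_i+\frac w2,\omega\setminus i\Big)dw\,dr .
\end{align*}
In particular $\E\int_0^tB_1\,dr\le CN$, with $C$ independent of all the parameters.

\emph{Step 2: rebinding.}
In $A_2$ we may replace $u^N$ by $u''$, by Lemma~\ref{rare}(ii) and Lemma~\ref{ghost}(iii) with
$n=1$. Lemma~\ref{loceq} then replaces $A_2/N$ by
\[
\sum_{c'}\frac{\mu^{c'}_{ab}}{Z_{c'}}\Big(\int\kappa^{c'}u''\Big)\int_0^t\langle\varphi,\pi^N_{c'}\rangle\,dr .
\]
Moreover $\int\kappa^{c'}u''\to q^{cc'}_{ab}$ in the limit \eqref{order}.

\emph{Step 3: new encounters.}
By \eqref{mecke} and Lemma~\ref{spread},
\[
|\Pi((B_1-B_2)\psi^2)|\le C\sqrt\vartheta\,\big(\cD(\psi)+\Pi(B_1\psi^2)\big).
\]
Lemma~\ref{entropy}(ii) shows that $N^{-1}\int_0^t(B_1-B_2)\,dr$ is negligible. Summing over
ordered pairs of species $(a,b)$, we have
\[
\frac{B_2}N=\frac1{N^2}\sum_{(i,j)}\varphi\Big(\frac{x_i}N\Big)k_\delta\Big(\frac{x_j-x_i}N\Big)
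e^{W_b(x_j)}\big(\one_{\{\Phi\le\delta\}}Q[u^N]\big)(x_i,\omega\setminus\{i,j\}),
\]
where
\[
Q[u](x,\omega)=\lambda\int\one_R\,e^{-W_b(y)}\min\{u(x,y,\omega),h_\lambda\}\,dy\le C_\lambda .
\]
We simplify this expression in three stages.

First, we replace $Q[u^N]$ by the local function $Q[u'']$. Apply Lemma~\ref{rare}(ii) to a constant
multiple of $N^{-1}\sum_j|Q[u^N]-Q[u'']|(x,\omega\setminus j)$. By \eqref{palm} and
Lemma~\ref{ghost}(iii) with $n=2$, the error vanishes as $N\to\infty$ and $\eps\to0$.

Second, we remove the indicator. By the Cauchy--Schwarz inequality, this changes $B_2/N$ by at most
\[
C_\lambda\big(N^{-1}\#\{i:\Phi(x_i,\omega\setminus i)>\delta\}\big)^{1/2}
\big\langle(k_\delta*\pi^N_b)^2,\pi^N_a\big\rangle^{1/2}.
\]
By \eqref{phi}, Lemma~\ref{rare}(i) and Lemma~\ref{Lp} with $p=3$, the expected time integral of
this bound has upper limit at most $C_\lambda\delta^{1/3}$.

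Third, approximate the kernel $k_\delta(y-x)$ uniformly by finite sums of products, and apply
Lemma~\ref{loceq} to each factor. The diagonal terms are $O(1/N)$. Since
$\langle e^{W_b}\rangle_b=1/Z_b$, this replaces $B_2/N$ by
\[
\frac{q''}{Z_aZ_b}\langle\varphi\,k_\delta*\pi^N_b,\pi^N_a\rangle,\qquad
q''=\lambda\int m\one_R\min\{u'',h_\lambda\}.
\]
As $\eps\to0$ and $R\to\infty$, the constant $q''$ tends to $\lambda\int m\min\{u_\lambda,h_\lambda\}$.
This differs from $\lambda\int mu_\lambda$ by at most $C\lambda\int u_\lambda^2h_\lambda^{-2}$.
Lemma~\ref{pair}(ii) and (iii) give $q''\to q^c_{ab}$. The factor multiplying $q''$ has a time
integral that is bounded in mean as $N\to\infty$, uniformly in $\delta$, by Lemma~\ref{Lp}. This
completes the proof.
\end{proof}

\subsection{Identification and uniqueness of the limit}\label{ss6}

The bindings contribute
\[
\frac12\sum_{a,b,c}(\delta_{sc}-\delta_{sa}-\delta_{sb})\,\beta^c_{ab}(t,\varphi)
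\]
to $\mathcal R^N_s(t,\varphi)$, up to an error of mean $O(1/N)$. The contributions of
dissociations and conversions equal their compensators, up to martingales of variance $O(1/N)$.
Lemma~\ref{loceq} applies to these compensators. It gives the conversion flux
$\nu_{ab}p_{ab}\hat\rho_a$, and the dissociation flux
\[
\mu^c_{ab}\hat\rho_c\int\kappa^c=\mu^c_{ab}\hat\rho_c\Big(q^c_{ab}+\sum_{c'}q^{cc'}_{ab}\Big)
\]
into ordered pairs $(a,b)$.

Insert these expressions and Proposition~\ref{binding} into Proposition~\ref{transport}. For fixed
$\delta$, the time integrals in the resulting identity are bounded continuous functionals on
$L^1([0,T];\mathcal M)$. We may therefore integrate against a test function in $t$ and pass to any
limit point $\rho$. By Lemma~\ref{Lp}, $\rho_a\,k_\delta*\rho_b\to\rho_a\rho_b$ in $L^1$ as
$\delta\to0$, with a deterministic bound. Hence $\rho$ is almost surely a weak solution of
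\eqref{pde} with initial data $\rho^0$.

By Lemma~\ref{Lp}, the reaction terms belong to $L^p$ for some $p>5/2$. Duhamel's formula then
shows that $\rho$ is bounded. The reaction terms are Lipschitz on bounded sets, so Duhamel's
formula and Gr\"onwall's inequality show that bounded weak solutions are unique. Thus the limit
point is deterministic, and $\pi^N\to\rho$ in probability in $L^1([0,T];\mathcal M)$.

The same identity, at a fixed time $t$, now shows that $\langle\varphi,\pi^N_s(t)\rangle$
converges in $L^1(\PP)$ to $\int\varphi\rho_s(t)$ for smooth $\varphi$. Continuous $\varphi$
follow by approximation, since the total mass is bounded. As $T$ was arbitrary,
Theorem~\ref{main} is proved. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{dense}}

By truncation, we may assume that $v\in H^1$ is bounded and, if $n=2$, has bounded support in $w$.
Let $\theta\in C_c^\infty(\R^3)$ have integral $1$. Then $v$ is the integral of all translates of
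$\theta(x)v$. Integration over translates is continuous, for the $H^1$ norms, on functions
supported in a fixed compact set of reactant positions. It therefore suffices to approximate
$\theta(x)v$, in the $H^1$ norm of Lebesgue measure times $G$, by smooth functions that depend on
the crowders in a bounded set. We denote $\theta(x)v$ again by $v$, and suppress the reactant
positions and the integration over them.

\emph{Step 1: localization.}
Let $\cF_r$ be generated by the crowders in the closed ball $B_r$ about the origin. Put
\[
V_r=\E_G[v\,|\,\cF_r],\qquad v_L=\frac1L\int_L^{2L}V_r\,dr .
\]
By \eqref{gnz}, $V_r=\mathcal N_r[v]/\mathcal N_r[1]$ evaluated at $\zeta=\eta\cap B_r$, where
\[
\mathcal N_r[v](\zeta)=\E_G\Big[v(\zeta\cup\eta')\,e^{-\sum_{p\in\zeta,\,p'\in\eta'}U(p-p')}
\one_{\{\eta'\cap B_r=\emptyset\}}\Big]
\]
and $\eta'$ has law $G$. This expression is absolutely continuous in $r$. It is also weakly
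differentiable in the points of $\zeta$, including across $\partial B_r$. Hence $V_r$ is a
c\`adl\`ag martingale whose jumps $\Delta V_r$ occur at the radii $r=|p|$, $p\in\eta$.
Differentiation gives
\begin{equation}\label{gradL}
\nabla_pv_L=\frac1L\int_L^{2L}\one_{\{|p|<r\}}\big(\E_G[\nabla_pv\,|\,\cF_r]-\gamma_p(r)\big)dr
-\frac{\one_{\{L<|p|<2L\}}}L\,\frac p{|p|}\,\Delta V_{|p|},
\end{equation}
where
\[
\gamma_p(r)=\operatorname{Cov}(v,b_{p,r}\,|\,\cF_r),\qquad
b_{p,r}=\sum_{p'\in\eta\setminus B_r}\nabla U(p-p').
\]

By martingale convergence, $v_L\to v$ in $L^2$, and the same holds for the derivatives in the
reactant positions. Likewise, the terms $\E_G[\nabla_pv|\cF_r]$ in \eqref{gradL} converge to
$(\nabla_pv)_p$. The jump term has squared norm at most
$L^{-2}\E_G\sum_r(\Delta V_r)^2\le L^{-2}\E_Gv^2$.

The covariance $\gamma_p(r)$ vanishes unless $r-r_0<|p|<r$, and $b_{p,r}$ is
$\cF_{r+r_0}$-measurable. The number of neighbors of $p$ is bounded, and $U$ is bounded below. So
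\eqref{gnz} gives
\[
\E_G[|b_{p,r}|^2\,|\,\cF_r]\le C\int_{\R^3}|\nabla U|^2e^{-U}\le C .
\]
It follows that $|\gamma_p(r)|^2\le C\,\E_G[(V_{r+r_0}-V_r)^2\,|\,\cF_r]$. For $r\le2L$, the shell
$r-r_0<|p|<r$ contains at most $CL^2$ crowders. Each crowder lies in the shell for an interval of
$r$ of length $r_0$. Therefore
\[
\E_G\sum_p\Big|\frac1L\int_L^{2L}\one_{\{|p|<r\}}\gamma_p(r)\,dr\Big|^2
\le C\int_L^{2L}\E_G(V_{r+r_0}-V_r)^2\,dr\le C\,\E_G(v-V_L)^2 .
\]
The right side tends to $0$, so $v_L\to v$ in $H^1$. In this estimate the area of the sphere is
exactly compensated by the factor $L^{-2}$, because the dimension is three.

\emph{Step 2: smoothing.}
Fix $L$. Let $\chi\in C_c^\infty(\R^3;[0,1])$ equal $1$ on $B_{2L+2}$. Let $\theta_\eps$ be a smooth
cutoff that equals $1$ on $[0,1+\eps]$ and $0$ on $[1+2\eps,\infty)$, with
$|\theta_\eps'|\le C/\eps$. Put
\[
\Xi_\eps=\prod_{\{p,p'\}\subset\eta}\big(1-\chi(p)\chi(p')\theta_\eps(|p-p'|)\big).
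\]
By \eqref{gnz} and the bound $e^{-U(x)}\le C(|x|-1)^2$, we have $G(\Xi_\eps\ne1)\le C_L\eps^3$. Also
$|\nabla\Xi_\eps|\le C_L/\eps$. Since $v_L$ is bounded, $\Xi_\eps v_L\to v_L$ in $H^1$.

The function $\Xi_\eps v_L$ vanishes unless the crowders in $B_{2L+2}$ are $(1+\eps)$-separated. On
such configurations, the law of $\eta\cap B_{2L}$ has a Poisson density that is bounded below.
Hence, after extension by zero, $\Xi_\eps v_L$ is a local Sobolev function for Lebesgue measure,
for each number of points. Mollify it in every coordinate with the same kernel. The result is
smooth and does not depend on distant crowders. In a bounded set, $G$ has a bounded Poisson density
and a bounded number of points, so the mollifications converge in $H^1$. \qed

\begin{thebibliography}{99}\small
\bibitem{Acda} R. M. Acda, A. Parvez, A. T. Apsley, H. Youk, Z. Luthey-Schulten, A free-energy
approach for stochastic reaction-drift-diffusion lattice simulations of crowded biological
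systems, arXiv:2611.22902.
\bibitem{BS} A. M. Berezhkovskii, A. Szabo, Theory of crowding effects on bimolecular reaction
rates, J. Phys. Chem. B 120 (2016).
\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein, W. D. Wick, An invariance principle for
reversible Markov processes. Applications to random motions in random environments, J. Stat.
Phys. 55 (1989).
\bibitem{Doi} M. Doi, Stochastic theory of diffusion-controlled reaction, J. Phys. A 9 (1976).
\bibitem{Dor} N. Dorsaz, C. De Michele, F. Piazza, P. De Los Rios, G. Foffi, Diffusion-limited
reactions in crowded environments, Phys. Rev. Lett. 105 (2010).
\bibitem{Fr} J. Fritz, Gradient dynamics of infinite point systems, Ann. Probab. 15 (1987).
\bibitem{FN} C. Fr\"ohner, F. No\'e, Reversible interacting-particle reaction dynamics, J. Phys.
Chem. B 122 (2018).
\bibitem{FOT} M. Fukushima, Y. Oshima, M. Takeda, \emph{Dirichlet Forms and Symmetric Markov
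Processes}, 2nd ed., de Gruyter, 2011.
\bibitem{GGM} A. Giunti, C. Gu, J.-C. Mourrat, Quantitative homogenization of interacting particle
systems, Ann. Probab. 50 (2022).
\bibitem{GS} I. V. Gopich, A. Szabo, Diffusion modifies the connectivity of kinetic schemes for
multisite binding and catalysis, Proc. Natl. Acad. Sci. USA 110 (2013).
\bibitem{HR} A. Hammond, F. Rezakhanlou, The kinetic limit of a system of coagulating Brownian
particles, Arch. Ration. Mech. Anal. 185 (2007).
\bibitem{HILS} M. Heldman, S. A. Isaacson, Q. Liu, K. Spiliopoulos, Mean field limits of
particle-based stochastic reaction-drift-diffusion models, arXiv:2309.03431.
\bibitem{ILS} S. A. Isaacson, Q. Liu, K. Spiliopoulos, Mean field limits for stochastic,
underdamped reactive Langevin dynamics models, arXiv:2606.03079.
\bibitem{IMS} S. A. Isaacson, J. Ma, K. Spiliopoulos, Mean field limits of particle-based
stochastic reaction-diffusion models, SIAM J. Math. Anal. 54 (2022).
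\bibitem{KOT} Y. Kawamoto, H. Osada, H. Tanemura, Uniqueness of Dirichlet forms related to infinite
systems of interacting Brownian motions, arXiv:1711.07796.
\bibitem{KY} J. S. Kim, A. Yethiraj, Effect of macromolecular crowding on reaction rates: a
computational and theoretical study, Biophys. J. 96 (2009).
\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems},
Springer, 1999.
\bibitem{KV} C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of
reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and
Quasi-linear Equations of Parabolic Type}, AMS, 1968.
\bibitem{LN} R. Lang, X. X. Nguyen, Smoluchowski's theory of coagulation in colloids holds
rigorously in the Boltzmann--Grad limit, Z. Wahrsch. Verw. Gebiete 54 (1980).
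\bibitem{LLN} T. S. Lim, Y. Lu, J. H. Nolen, Quantitative propagation of chaos in a bimolecular
chemical reaction-diffusion model, SIAM J. Math. Anal. 52 (2020).
\bibitem{MP} M. Michelen, W. Perkins, Analyticity for classical gasses via recursion, Comm. Math.
Phys. 399 (2023).
\bibitem{Mo} J. Morgan, Global existence for semilinear parabolic systems, SIAM J. Math. Anal. 20
(1989).
\bibitem{Os} H. Osada, An invariance principle for Markov processes and Brownian particles with
singular interaction, Ann. Inst. H. Poincar\'e Probab. Statist. 34 (1998).
\bibitem{Pi} M. Pierre, Global existence in reaction-diffusion systems with control of mass: a
survey, Milan J. Math. 78 (2010).
\bibitem{Qu} J. Quastel, Diffusion of color in the simple exclusion process, Comm. Pure Appl.
Math. 45 (1992).
\bibitem{Ru} D. Ruelle, Superstable interactions in classical statistical mechanics, Comm. Math.
Phys. 18 (1970).
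\bibitem{Sz} A.-S. Sznitman, Propagation of chaos for a system of annihilating Brownian spheres,
Comm. Pure Appl. Math. 40 (1987).
\bibitem{Va} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor
interactions II, Pitman Res. Notes Math. Ser. 283 (1993).
\bibitem{ZRM} H.-X. Zhou, G. Rivas, A. P. Minton, Macromolecular crowding and confinement:
biochemical, biophysical, and potential physiological consequences, Annu. Rev. Biophys. 37 (2008).
\end{thebibliography}

\end{document}
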